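\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\Kal}{\mathrm{Kal}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fd}{\mathfrak{d}}

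\begin{document}
\title[Langlands-Shahidi and Artin local $\gamma$-factors]{Langlands-Shahidi local $\gamma$-factors are Artin factors: The case of large residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\pi$ be a generic representation of a maximal Levi subgroup of a quasi-split group over a $p$-adic field $F$. We prove that the Langlands-Shahidi $\gamma$-factors of $\pi$ and of all its twists are the Artin $\gamma$-factors of one L-parameter, as soon as $p$ exceeds a bound depending only on the rank. The exceptional groups are included, and there is no condition on the depth of $\pi$ or on the ramification of $F$. The parameter agrees with that of Fargues and Scholze over a finite unramified extension of $F$. It agrees with it over $F$ when the torus underlying the supercuspidal support of $\pi$ is maximally unramified. The proof carries a theorem of Gan and Lomel\'i from function fields to $F$. The theory of close fields can do this only when $F$ is very ramified compared with the depth of $\pi$. We instead compare whole families of representations, by showing that the mean square of the difference between the two sides depends only on the residue field.
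\end{abstract}
\tableofcontents

\section{Introduction}

Let $G$ be a quasi-split connected reductive group over a $p$-adic field $F$, and let $P=MN$ be a maximal parabolic subgroup. The adjoint action of ${}^LM$ on the Lie algebra of ${}^LN$ is a sum of graded pieces $r_1,r_2,\dots$. Fix a non-trivial additive character $\psi$ of $F$. The Langlands-Shahidi method \cite{Sha90} attaches factors $\gamma^{\Sh}(s,\pi,r_i,\psi)$ to every irreducible $\psi$-generic representation $\pi$ of $M(F)$. One expects $\pi$ to have an L-parameter $\phi_\pi$ such that
\begin{equation}\label{eq:goal}
\gamma^{\Sh}(s,\pi,r_i,\psi)=\gamma(s,r_i\circ\phi_\pi,\psi),
\end{equation}
where the right hand side is the Artin factor of Deligne and Langlands.

Artin factors are stable under highly ramified twists \cite{Del73}. Hence \eqref{eq:goal} implies the stability of $\gamma^{\Sh}$. Much of the interest in stability comes from its use as a step towards \eqref{eq:goal}; see \cite{Sha12}. Stability has been studied through partial Bessel functions in \cite{Sha02,CPSS08,CST17}. Deng and She treated $\mathrm{GL}_r\times\mathrm{Sp}_{2m}$ in \cite{DS23}, which is the starting point of the present paper, and the exterior cube of $\mathrm{GL}_6$ in \cite{DS26}.

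The equality \eqref{eq:goal} itself has been obtained one family at a time. For $\mathrm{GL}_a\times\mathrm{GL}_b$ it is part of the local Langlands correspondence, and the standard factors of classical groups reduce to this case by functoriality. Henniart \cite{Hen10} proved it up to a root of unity for the exterior and symmetric square, and Cogdell, Shahidi and Tsai \cite{CST17} proved it exactly. The twisted squares are due to She \cite{She23}, the Asai factors to Shankman \cite{Shan18}, and the Asai cube to Henniart and Lomel\'i \cite{HL17}. Over local function fields, Gan and Lomel\'i \cite{GL18} proved it for all groups, using the global parameters of V.~Lafforgue. Their argument has no analogue over number fields, since the global parameters are missing.

Fargues and Scholze \cite{FS} attach a semisimple parameter $\phi_\pi^{\FS}:W_F\to{}^LM$ to every $\pi$. For large $p$ the supercuspidal support $(L,\pi_c)$ of $\pi$ comes from Yu's construction, and so it carries an elliptic maximal torus $S$ of $L$; see Section 3. For a character $\chi$ of $M(F)$, let $a_\chi$ be the corresponding cocycle of $W_F$ in the center of $\widehat M$. Our main result is the following.

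\begin{thm}\label{thm:main}
For every $n$ there is a constant $p_0(n)$ with the following property. Let $F$ be any finite extension of $\mathbb Q_p$ with $p>p_0(n)$. Let $G$ be quasi-split, semisimple and simply connected of absolute rank at most $n$, and let $\pi$ be an irreducible $\psi$-generic representation of $M(F)$. Then there is a semisimple L-parameter $\phi_\pi:W_F\to{}^LM$ such that:
\begin{enumerate}
\item For every $i$ and every character $\chi$ of $M(F)$,
$$\gamma^{\Sh}(s,\pi\otimes\chi,r_i,\psi)=\gamma(s,r_i\circ(a_\chi\phi_\pi),\psi).$$
\item The parameters $\phi_\pi$ and $\phi_\pi^{\FS}$ are conjugate on the Weil group of a finite unramified extension of $F$, in particular on inertia. Moreover $\det r_i\circ\phi_\pi=\det r_i\circ\phi_\pi^{\FS}$.
\item If $S$ is maximally unramified in $L$, then $\phi_\pi=\phi_\pi^{\FS}$.
\end{enumerate}
\end{thm}

Simple connectedness costs nothing, because both sides of \eqref{eq:goal} are unchanged by pulling back to the simply connected cover of the derived group. The theorem covers the spin and half-spin factors, and the factors of degree $27$ and $56$ of $E_6$ and $E_7$. For unramified $G$, the hypothesis in (3) says that $S$ splits over an unramified extension. It puts no bound on the depth.

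\begin{cor}\label{cor:main}
Suppose in addition that $\pi$ is supercuspidal. Then the Langlands-Shahidi $L$- and $\epsilon$-factors of $\pi$ are those of $r_i\circ\phi_\pi$, and their conductors are the Artin conductors of $r_i\circ\phi^{\FS}_\pi$. If $r_i\circ\phi_\pi^{\FS}$ has no non-zero inertia invariants, then $\gamma^{\Sh}(s,\pi,r_i,\psi)/\gamma(s,r_i\circ\phi_\pi^{\FS},\psi)$ is a root of unity.
\end{cor}

By (1), (2) and Deligne's theorem, the stability conjectured in \cite{DS23} also follows for generic representations and these primes.

The theorem falls short of the full expectation in three ways. First, the constant $p_0(n)$ comes from quantifier elimination; we do not compute it, and small primes are not covered. Second, we do not construct monodromy operators for non-supercuspidal $\pi$. Third, outside case (3) we do not prove that $\phi_\pi=\phi_\pi^{\FS}$. We prove that both lie in an explicit set of parameters, of size bounded in terms of $n$, whose members differ only at Frobenius. This is the ambiguity left open by Cotner and Feng \cite{CF26b} in their comparison of $\phi^{\FS}$ with Kaletha's parameters. Our proof shows that $\phi_\pi$ can be taken to be Kaletha's parameter whenever that comparison is complete over the function field with the same residue field as $F$.

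The strategy is to deduce \eqref{eq:goal} from the theorem of Gan and Lomel\'i. Comparisons of this kind usually go through the close fields of Deligne and Kazhdan, as in \cite{Del84,Gan15,LH24}. They require $F$ to be very ramified relative to the depth, and say almost nothing about $\mathbb Q_p$. Indeed, the deep unit groups of $\mathbb Q_p$ and $\mathbb F_p((t))$ are not isomorphic, so their characters cannot be matched one by one. We therefore fix only the leading terms of the characters in Yu's construction, and let the characters vary. In this family the local coefficient and the Artin factor are both Mellin transforms. By orthogonality of characters, the mean square of their difference is a linear combination of volumes of definable sets. For large $p$ these volumes depend only on the residue field. The mean square vanishes in characteristic $p$, so it vanishes for $F$.

The use of definable sets follows the transfer principles of \cite{CL10,CHL11,CGH16}, and supercuspidal characters near the identity were studied by such methods in \cite{CCGS11}. Two points are different here. The wild characters and the representations of finite groups are not definable, and we do not need them to be: the former are averaged out, and the latter enter only as coefficients. We also need to know that generic supercuspidal representations are non-singular. We prove this over absolutely unramified fields, and then move it to $F$ by the same transfer.

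\section{Construction of the local $\gamma$-factors}

In Sections 2 to 5, $F$ is a non-archimedean local field of any characteristic. We write $\OO,\mathfrak p,\varpi,k$ for its integers, maximal ideal, uniformizer and residue field, and $q=|k|$. We write $I_F\supset P_F$ for the inertia and wild inertia subgroups of $W_F$. We fix an isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$ for some prime $\ell\ne p$.

Let $H$ be a quasi-split group with a pinning and Borel subgroup $TU$. The pinning and $\psi$ define a generic character of $U(F)$, also denoted $\psi$. Let $Q=LN$ be a standard maximal parabolic subgroup, and put $U_L=U\cap L$. Let $\tilde\alpha\in X^*(L)\otimes\mathbb Q$ be the multiple of $\rho_Q$ that takes the value $1$ on the simple coroots in $N$. Write $|\tilde\alpha(m)|=q^{-\nu(m)}$. The weights of $r_j$ are the coroots $\beta^\vee$ with $\beta$ in $N$ and $j(\beta):=\langle\tilde\alpha,\beta^\vee\rangle=j$. Each has multiplicity one.

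Let $w=w_Hw_L$ be the product of the long Weyl elements, and let $L'N'$ be the standard parabolic subgroup with $L'=wLw^{-1}$. Let $\dot w$ and $\dot w'$ be the Tits lifts of $w$ and $w^{-1}$. Let $\pi$ be an irreducible $\psi$-generic representation of $L(F)$ with Whittaker functional $\omega$. For $f$ in the normalized induction of $\pi\otimes|\tilde\alpha|^s$, and $f'$ in the target of the intertwining operator $\mathcal J$, put
$$\mathcal Jf(h)=\int_{N'}f(\dot w^{-1}u'h)\,du',$$
$$\Omega(f)=\int_{N'}\omega(f(\dot w^{-1}u'))\psi^{-1}(u')\,du',\qquad
\Omega'(f')=\int_{N}\omega(f'(\dot w'^{-1}u))\psi^{-1}(u)\,du .$$
The measures are the usual self-dual ones. The local coefficient is defined by $\Omega=C^H(s,\pi)\,\Omega'\circ\mathcal J$.

For $a\in\mathbb Z$, let $U_a\subset U(F)$ be the compact open subgroup where the coordinate along each absolute root $\beta$ has valuation at least $-a\,\mathrm{ht}(\beta)$. The integrals $\Omega$ and $\Omega'$ are stable. That is, they can be computed over $N'\cap U_a$ and $N\cap U_a$ for all $a\geq a_0$, where $a_0$ depends only on the conductor of $\psi$ and on an open subgroup fixing the section. See \cite[\S2]{CS80} and \cite[\S3]{Sha81}.

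By the construction of the $\gamma$-factors,
\begin{equation}\label{eq:C}
C^H(s,\pi)=c_\psi\prod_j\gamma^{\Sh}(js,\pi,r_j,\psi).
\end{equation}
Here $c_\psi$ is a monomial in the Langlands constants $\lambda(F_1/F,\psi)$ of subfields $F_1$ of the splitting field. See \cite{KS88,Sha90} in characteristic zero and \cite{Lom15} in characteristic $p$; a uniform account is in \cite{GK26}. We normalize the $r_j$ and class field theory so that \eqref{eq:goal} holds for principal series. With other conventions, contragredients appear in \eqref{eq:C}. For a parameter $\phi$ of $L$ we put
$$C^H(s,\phi)=c_\psi\prod_j\gamma(js,r_j\circ\phi,\psi).$$

\begin{thm}[Gan-Lomel\'i, Genestier-Lafforgue, Li-Huerta]\label{thm:charp}
If $F$ has positive characteristic and $\pi$ is $\psi$-generic and supercuspidal, then $C^H(s,\pi)=C^H(s,\phi_\pi^{\FS})$.
\end{thm}

Gan and Lomel\'i \cite{GL18} globalize $\pi$ to a generic cuspidal representation whose other components lie in principal series. They compare the two functional equations, and obtain \eqref{eq:goal} for the local component of Lafforgue's parameter. Its semisimplification is the Genestier-Lafforgue parameter of $\pi$ \cite{GeL17}, which is $\phi_\pi^{\FS}$ by \cite{LH23}.

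Now let $G$ be as in Theorem \ref{thm:main}, and let $L$ be a standard Levi subgroup. Let $\mathcal H$ be the finite set of quasi-split groups $H$, each with a maximal parabolic subgroup $LN$, whose coroots are among those of $G$. We extend the pinning of $L$ to each $H$. We shall prove:

\begin{thm}\label{thm:sc}
Let $F$ be $p$-adic with $p>p_0(n)$, and let $\pi$ be a $\psi$-generic supercuspidal representation of $L(F)$. There is a parameter $\phi_\pi$ of $L$ such that
\begin{equation}\label{eq:sc}
C^H(s,\pi\otimes\chi)=C^H(s,a_\chi\phi_\pi)
\end{equation}
for all $H\in\mathcal H$ and all characters $\chi$ of $L(F)$. It is conjugate to $\phi^{\FS}_\pi$ over a finite unramified extension, and over $F$ if $S$ is maximally unramified. Every character of ${}^LL$ takes the same values on $\phi_\pi$ and $\phi_\pi^{\FS}$.
\end{thm}

This implies Theorem \ref{thm:main}. Indeed, a generic representation of $M(F)$ embeds in one induced from a generic supercuspidal representation $\pi_c$ of some $L$. By multiplicativity \cite[Theorem 3.5]{Sha90}, its $\gamma$-factors are products of $\gamma$-factors of twists of $\pi_c$, attached to groups in $\mathcal H$. By Shahidi's induction \cite[\S4]{Sha90}, a factor with $j\geq2$ is the first factor for another group of $\mathcal H$ with fewer graded pieces, possibly after a twist by a character of $L(F)$. So \eqref{eq:C} and \eqref{eq:sc} give the equality of the individual factors, by induction on the number of pieces. Artin factors are additive, and $\phi^{\FS}$ is compatible with parabolic induction \cite[Theorem I.9.6]{FS}. Hence $\phi_{\pi_c}$, viewed in ${}^LM$, has the required properties.

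From now on $\pi$ is a supercuspidal representation of $L(F)$. The word \emph{bounded} means bounded in terms of $n$. We assume that $p$ is larger than each of the finitely many bounded quantities that occur.

\section{Residual data of supercuspidal representations}

\subsection{A model for the torus}
Let $E=F_f(\varpi_E)$, where $F_f/F$ is unramified of degree $f$ and $\varpi_E^e=\varpi$. Since $p$ is large, we can choose bounded $e$ and $f$ so that $E/F$ is Galois and contains all extensions of $F$ up to any prescribed bounded degree. Put $\Gamma=\Gal(E/F)$. Its order is prime to $p$. Let $\bL\supset\bT$ be the split models of $L\supset T$ over $\mathbb Z$, so that $L(E)=\bL(E)$.

\begin{lem}\label{lem:model}
For suitable bounded $e$ and $f$, every maximal torus of $L$ has the form $g\bT g^{-1}$ with $g\in L(E)$, where $n_\sigma=g^{-1}\sigma(g)$ lies, for all $\sigma\in\Gamma$, in the finite group generated by $\bT[e]$ and the Tits lifts.
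\end{lem}

\begin{proof}
The torus splits over a Galois extension $E_0/F$ of bounded degree $m$, which we may assume splits $L$. Choose $g\in L(E_0)$ and write $g^{-1}\sigma(g)=z_\sigma\dot w_\sigma$ with $z_\sigma\in\bT(E_0)$. Tits lifts are permuted by pinned automorphisms and multiply up to $\bT[2]$. So $z_\sigma^2$ is a cocycle for the action $\sigma_*=\mathrm{Int}(\dot w_\sigma)\circ\sigma$ on $\bT(E_0)$. The cohomology is killed by $m$, so $z_\sigma^{2m}=z^{-1}\sigma_*(z)$ for some $z\in\bT(E_0)$. Choose $v$ with $v^{2m}=z^{-1}$, defined over an extension of bounded degree. Replacing $g$ by $gv$ replaces $z_\sigma$ by $z_\sigma v^{-1}\sigma_*(v)$, which has order dividing $2m$.
\end{proof}

\subsection{Yu's construction in coordinates}
By \cite{Yu01,Fin21a,Fin21b}, every supercuspidal representation of $L(F)$ is a twist of a representation $\pi(\theta)=\mathrm{c}\text{-}\!\Ind_K^{L(F)}\rho$ built from the following data.
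\begin{itemize}
\item Twisted Levi subgroups $L^0\subsetneq\dots\subsetneq L^d=L$, and a maximal torus $S\subset L^0$ which is elliptic in $L$ and maximally unramified in $L^0$. It determines a vertex $x$ of the reduced building of $L^0$. Let $K^0$ be the stabilizer of $x$ in $L^0(F)$.
\item An irreducible representation $\kappa$ of $K^0/L^0(F)_{x,0+}$. Its restriction to the parahoric subgroup is cuspidal and meets a Deligne-Lusztig representation attached to $S$.
\item Depths $0<t_0<\dots<t_{d-1}$ in $\frac1e\mathbb Z$, and a unitary character $\theta=(\theta_i)$ of $A=\prod_{i<d}D_i(F)$, where $D_i=L^i/L^i_{\rm der}$. Each $\theta_i$ is $L^{i+1}$-generic of depth $t_i$.
\end{itemize}
The groups $L^i_{\rm der}$ are simply connected. The characters can be assumed to factor through the $D_i$, after moving depth-zero characters into $\kappa$ \cite[\S3.7]{Kal19}. We have moved the last character, and the absolute values of the others, into the twist. We write $\det_i:L^i\to D_i$ for the projection and put $D=L/L_{\rm der}$.

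Apply Lemma \ref{lem:model} to $S$. Let $\Gamma$ act on $\bL(E)$ by $\mathrm{Int}(n_\sigma)\circ\sigma$; from now on a superscript $\Gamma$ refers to this action. Put
$$\mathcal T=\{g\in L(E): g^{-1}\sigma(g)=n_\sigma\text{ for all }\sigma\in\Gamma\}.$$
This is a torsor under $L(F)$, and each $g\in\mathcal T$ identifies $\bL(E)^\Gamma$ with $L(F)$. We regard $K$ as a subgroup of $\bL(E)^\Gamma$. The $L^i$ become split Levi subgroups $\bL^i\supset\bT$, with root systems $R_i$. The action preserves $\bL(\OO_E)$, so it fixes the corresponding point of the apartment of $\bT$. As $S$ is elliptic, that point is $x$.

Normalize the valuation by $\ord\varpi=1$, and denote congruence subgroups by their level. Put
$$\mathbf K^0=\varpi_E^{X_*(Z(\bL))}\,\bL^0(\OO_E),\qquad
\mathbf J^{i+1}=\big\langle\,\bL^i(E)_{t_i},\ \mathbf U_\beta(E)_{t_i/2}\ :\ \beta\in R_{i+1}\setminus R_i\,\big\rangle .$$
Let $\mathbf J^{i+1}_{++}$ be defined in the same way with the levels $t_i+$ and $(t_i/2)+$. Yu's groups are $J^i=(\mathbf J^i)^\Gamma$ and $K=K^0J^1\cdots J^d$. We also have $K^0=(\mathbf K^0)^\Gamma$, by the Cartan decomposition of $\bL^0(E)$ and the anisotropy of $Z(L^0)/Z(L)$.

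The quotient $\overline{\mathbf K}{}^0=\mathbf K^0/\bL^0(E)_{0+}$ is $X_*(Z(\bL))\times\bL^0(k_E)$. The quotient $\overline{\mathbf J}{}^{i+1}=\mathbf J^{i+1}/\mathbf J^{i+1}_{++}$ has coordinates in $\Lie\bL^i(k_E)$ and, if $et_i$ is even, one further coordinate in $k_E$ for each $\beta\in R_{i+1}\setminus R_i$. The group laws, the action of $\overline{\mathbf K}{}^0$ on $\overline{\mathbf J}{}^{i+1}$, and the action of $\Gamma$ are given in these coordinates by the reductions of the Chevalley formulas. Put
$$\overline K=\Big(\overline{\mathbf K}{}^0\ltimes\prod_i\overline{\mathbf J}{}^i\Big)^\Gamma .$$
Let $\widetilde K$ be the iterated semidirect product of $K^0,J^1,\dots,J^d$, which maps onto $K$. There are homomorphisms
$$\red:\widetilde K\to\overline K,\qquad \ab:\widetilde K\to A,\quad \ab(k_0,j_1,\dots,j_d)=\big(\textstyle\det_i(k_0j_1\cdots j_i)\big)_{i<d}.$$
The first is onto, since $\Gamma$ has no cohomology in pro-$p$ groups. Yu's definition \cite[\S4]{Yu01} says that the pull-back of $\rho$ to $\widetilde K$ is
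\begin{equation}\label{eq:rho}
(\theta\circ\ab)\otimes(\bar\rho\circ\red).
\end{equation}
Here $\bar\rho$ is the tensor product of $\kappa$ and the Weil-Heisenberg representations of the groups $(\overline{\mathbf K}{}^0\ltimes\overline{\mathbf J}{}^{i+1})^\Gamma$. These are constructed in \cite[\S\S10--11]{Yu01} from the root coordinates and from the \emph{leading term} $\bar\theta$ of $\theta$. By this we mean the restriction of $\theta$ to $A_0/A_+$, where
$$A_0=\prod_{i<d}D_i(F)_{t_i},\qquad A_+=\prod_{i<d}D_i(F)_{t_i+}.$$
Angular components identify $A_0/A_+$ with a space of $\Gamma$-fixed vectors over $k_E$.

\begin{lem}\label{lem:char}
Let $\mathcal K$ be the image of $\widetilde K$ in $K\times\overline K$. Then $\ab$ induces a homomorphism $\mathcal K\to A/A_+$. The function
\begin{equation}\label{eq:Theta}
\Theta(m)=\sum_{y\,:\,(m,y)\in\mathcal K}\tr\bar\rho(y)\,\theta(\ab(m,y))\qquad(m\in\bL(E)^\Gamma)
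\end{equation}
is a positive multiple of the character of $\rho$, extended by zero.
\end{lem}

\begin{proof}
Suppose $(k_0,j_1,\dots,j_d)$ is trivial in $K\times\overline K$. Then $j_l\in\mathbf J^l_{++}$ for all $l$, and $k_0j_1\cdots j_i=(j_{i+1}\cdots j_d)^{-1}$. The right hand side lies in the group generated by $\bL^i(E)_{t_i+}$ and the $\mathbf U_\beta(E)_{(t_i/2)+}$ with $\beta\notin R_i$. That group meets $\bL^i(E)$ in $\bL^i(E)_{t_i+}$. This proves the first claim. By \eqref{eq:rho}, each term of \eqref{eq:Theta} equals $\tr\rho(m)$. For $m\in K$ the number of terms is the order of the finite group $\mathcal K\cap\overline K$.
\end{proof}

\subsection{Changing the field}
\begin{defn}
The \emph{residual datum} $\fd$ of $\pi(\theta)$ consists of the extension $k_E/k$, the action of $\Gamma$ on $k_E$ and on the root datum, the reductions of $\sigma(\varpi_E)/\varpi_E$ and of $n_\sigma$, the root systems $R_i$, the depths $t_i$, the leading term $\bar\theta$, and $\kappa$ as a representation of $(\overline{\mathbf K}{}^0)^\Gamma$.
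\end{defn}

Let $F'$ be another local field with residue field $k$ and a chosen uniformizer. Roots of unity of order prime to $p$ lift uniquely, so $\fd$ defines an extension $E'/F'$, a cocycle $n_\sigma$, and all the groups above over $F'$. The objects $\overline K$, $A_0/A_+$ and $\bar\rho$ are the same for $F$ and $F'$. The conditions imposed on $S$ and $\kappa$ concern only the root datum and the reductive quotient at $x$, and genericity of $\theta$ is a condition on $\bar\theta$. Suppose that $\mathcal T$ is non-empty over $F'$. Then \emph{every} unitary character $\theta'$ over $F'$ with leading term $\bar\theta$ defines an irreducible supercuspidal representation $\pi(\theta')$, and Lemma \ref{lem:char} holds for it.

Similarly, if $\psi$ is trivial on $\mathfrak p^{b+1}$ but not on $\mathfrak p^b$, its leading term is the pair consisting of $b$ and the resulting character of $\mathfrak p^b/\mathfrak p^{b+1}\simeq k$. The uniformizers identify $W_F/P_F$ with $W_{F'}/P_{F'}$. This identification respects class field theory for tame characters. It also respects the local constants of tame representations, for additive characters with the same leading term \cite{Del84}. In particular $c_\psi$ is the same for both fields.

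\section{Mellin transforms and their dependence on the field}

We use the Denef-Pas language. It has one sort each for the valued field, the residue field and $\mathbb Z$, together with the valuation, the angular component and a constant for $\varpi$. A point with coordinates in $k$ and $\mathbb Z$ is called \emph{residual}. A definable submanifold of $F^m$ carries a canonical measure, which on a linear subspace $V$ gives volume one to $V\cap\OO^m$. We need only the following form of the transfer principle \cite{Pas89,CL08,CL10}; see also \cite{CHL11}.

\begin{thm}[Pas, Cluckers-Loeser]\label{thm:vol}
Let $\mathcal G(y)$ and $X(g,y)$ be definable families of manifolds, where $y$ is residual and $g\in\mathcal G(y)$. There is a constant, depending only on the defining formulas, with the following property. For local fields of residue characteristic larger than this constant, $\int_{\mathcal G(y)}\vol X(g,y)\,dg$ depends only on $y$ and the residue field.
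\end{thm}

The constant does not depend on the integer coordinates of $y$. This is why our results are uniform in the depth.

The groups and maps of Section 3 belong to finitely many definable families with residual parameters. To see this, present $F_f$ by a monic lift of an irreducible polynomial over $k$. The elements of $\Gamma$ and the entries of $n_\sigma$ are then Hensel lifts of residual parameters. Different lifts of the polynomial give canonically isomorphic objects. We may therefore integrate over the lifts, and we suppress them from the notation. The valuation and angular component of $E$ are definable. Hence so are $\mathcal T$, the congruence subgroups and the map $\red$. For $\red$ on $\mathbf K^0$, note that the central factor is determined, up to level $0+$, by its valuations and angular components. The set $\mathcal K$ and the map $\mathcal K\to A/A_+$ are defined by quantifying over the decompositions $k_0j_1\cdots j_d$. The depths enter as integer variables.

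\begin{defn}\label{def:mellin}
Suppose that the following are given definably, with residual parameters:
\begin{itemize}
\item an abelian group $\mathcal A$, with compact open subgroups $\mathcal A_+\subset\mathcal A_0$ and an identification of $\mathcal A_0/\mathcal A_+$ with a residual group;
\item a compact manifold $\mathcal G$;
\item for $g\in\mathcal G$ and residual $y$, a manifold $X(g,y)$ of finite volume and a map $h:X(g,y)\to\mathcal A/\mathcal A_+$.
\end{itemize}
Let $c$ be \emph{any} finitely supported complex function of $y$, and let $\bar\lambda$ be any character of $\mathcal A_0/\mathcal A_+$. Let $\Lambda$ be the compact set of unitary characters of $\mathcal A$ extending $\bar\lambda$. The function
$$\mathcal M(g,\lambda)=\sum_yc(y)\int_{X(g,y)}\lambda(h(z))\,dz\qquad(g\in\mathcal G,\ \lambda\in\Lambda)$$
is called a \emph{residual Mellin transform}. We require it to be continuous.
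\end{defn}

The same formulas, with the same $c$ and $\bar\lambda$, define a function $\mathcal M_F$ for each field $F$ with residue field $k$. Sums and products of boundedly many residual Mellin transforms are again of this form: take disjoint unions or products of the manifolds.

\begin{prop}\label{prop:transfer}
There is a constant, depending only on the defining formulas and not on $c$, $\bar\lambda$ or the residual parameters, with the following property. If $F$ and $F'$ have the same residue field, of characteristic larger than this constant, then $\mathcal M_F$ vanishes identically if and only if $\mathcal M_{F'}$ does.
\end{prop}

\begin{proof}
The set $\Lambda$ is a torsor under the compact dual of $\mathcal A/\mathcal A_0$. For its invariant probability measure, $\int_\Lambda\lambda(a)\,d\lambda$ equals $\bar\lambda(a)$ if $a\in\mathcal A_0$, and is zero otherwise. Therefore
$$\int_{\mathcal G}\int_\Lambda|\mathcal M(g,\lambda)|^2\,d\lambda\,dg
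=\sum_{y,y'}\ \sum_{\bar a\in\mathcal A_0/\mathcal A_+}c(y)\overline{c(y')}\,\bar\lambda(\bar a)\int_{\mathcal G}\vol X(g,y,y',\bar a)\,dg,$$
where
$$X(g,y,y',\bar a)=\{(z,z')\in X(g,y)\times X(g,y'): h(z)h(z')^{-1}=\bar a\}.$$
This is a definable family, and $(y,y',\bar a)$ is residual. By Theorem \ref{thm:vol}, the right hand side is the same for $F$ and $F'$. The left hand side vanishes exactly when the continuous function $\mathcal M$ does.
\end{proof}

\section{Local coefficients and Artin factors as Mellin transforms}

Fix a residual datum $\fd$, a leading term for $\psi$, and an integer $t>0$. We take
$$\mathcal A=A\times D(F)\times F,\qquad \mathcal A_0=A_0\times D(F)_t\times\mathfrak p^b,\qquad \mathcal A_+=A_+\times D(F)_t\times\mathfrak p^{b+1}.$$
Thus $\lambda=(\theta,\chi,\psi)$ runs over the unitary triples in which $\theta$ and $\psi$ have the given leading terms and $\chi$ is trivial on $D(F)_t$. Every character of $L(F)$ factors through $D(F)$, since $L_{\rm der}$ is quasi-split and simply connected. Let $\mathcal G$ be the compact open subset of $\mathcal T$ cut out by a lower bound on the valuations of the entries of $g$ and $g^{-1}$.

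\subsection{The local coefficient}
For $g\in\mathcal G$ and $m\in L(F)$ put
$$W_g(m)=\chi(m)\int_{U_L(F)}\Theta(g^{-1}vmg)\,\psi^{-1}(v)\,dv .$$
The function $\Theta$ is a finite sum of matrix coefficients of $\pi(\theta)$. If $\pi(\theta)$ is not $\psi$-generic, then $W_g=0$. Otherwise, by the uniqueness of Whittaker functionals, $W_g(m)=\omega((\pi(\theta)\otimes\chi)(m)\mathsf v)$ for some vector $\mathsf v$. One open subgroup fixes $\mathsf v$ for all $(g,\lambda)\in\mathcal G\times\Lambda$.

The number $W_g(1)$ does not depend on $\chi$. It is a positive multiple of the multiplicity of $\psi$ in the conjugate of $\rho$ restricted to $U_L(F)\cap gKg^{-1}$. By Mackey theory,
\begin{equation}\label{eq:generic}
\pi(\theta)\text{ is $\psi$-generic}\iff W_g(1)\neq0\text{ for some }g\in\mathcal T.
\end{equation}

Fix $H\in\mathcal H$. Put $N'_0=N'\cap U_{-b-1}$, on which $\psi$ is trivial. Let $\mathcal X_a$ be the set of $(u,u')\in(N\cap U_a)\times N'(F)$ such that
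$$\dot w^{-1}u'\dot w'^{-1}u\in N(F)\,m\,\dot w^{-1}N'_0$$
for some $m=m(u,u')\in L(F)$. This $m$ is unique. The next formula is in the spirit of \cite{Sha02}, but we do not pass to the $U_L$-orbits.

\begin{prop}\label{prop:aut}
For $\mathrm{Re}(s)$ large put
$$Z(s)=\int_{\mathcal X_a}\delta_Q^{1/2}(m)\,q^{-s\nu(m)}\,W_g(m)\,\psi^{-1}(u)\,du'\,du .$$
If $a$ is large enough, then for all $(g,\lambda)\in\mathcal G\times\Lambda$ with $\pi(\theta)$ $\psi$-generic,
$$Z(s)=\vol(N_0')\,W_g(1)\,C^H(s,\pi(\theta)\otimes\chi)^{-1}.$$
The function $W_g(1)$, and the coefficient of each power $q^{-ls}$ in $Z(s)$, are residual Mellin transforms.
\end{prop}

\begin{proof}
Let $f$ be the section supported on $Q\dot w^{-1}N_0'$ and equal to $\mathsf v$ on $\dot w^{-1}N'_0$. Then $\Omega(f)=\vol(N'_0)W_g(1)$. One open subgroup fixes $f$, and hence $\mathcal Jf$, for all $s$, $g$ and $\lambda$. So $\Omega'(\mathcal Jf)$ can be computed over $N\cap U_a$, with $a$ independent of these variables. Inserting the convergent integral for $\mathcal J$ gives $\Omega'(\mathcal Jf)=Z(s)$. This proves the formula.

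The function $\nu$ of the $L$-component in the Iwasawa decomposition is proper on the opposite unipotent radical. Hence the part of $\mathcal X_a$ where $\nu(m)=l$ is compact and open, and $m$ stays in a compact set there. The factor $\delta_Q^{1/2}(m)$ is constant on this part. Since $K$ is compact modulo the center, only a compact set of $v$, and finitely many $y\in\overline K$, contribute when we insert \eqref{eq:Theta}. We take
$$X(g,y)=\{(u,u',v): (u,u')\in\mathcal X_a,\ \nu(m)=l,\ (g^{-1}vmg,y)\in\mathcal K\}.$$
The three components of $h$ are $\ab(g^{-1}vmg,y)$, the image of $m$ in $D(F)$, and minus the sum of the simple root coordinates of $u$ and $v$. The coefficient $c(y)$ is a constant times $\tr\bar\rho(y)$. We use logarithmic coordinates on the unipotent groups. In these, the self-dual measures differ from the canonical ones by powers of $q^{1/2}$ that depend only on $\fd$, $H$ and $b$. The case of $W_g(1)$ is the same, without the variables $u$ and $u'$.
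\end{proof}

\subsection{The Artin factor}
Let $\widehat T\subset\widehat L^0\subset\widehat L$ be the dual groups of $\bT\subset\bL^0\subset\bL$. Let $w_\sigma$ be the automorphism by which $\sigma$ acts on $\widehat T$, viewed as the dual torus of $S$. The dual tori $\widehat D_i$ lie in the center of $\widehat L^0$. Let $a_\theta$ be the product of the cocycles $W_F\to\widehat D_i$ attached to the $\theta_i$.

A parameter $\tau:W_F/P_F\to{}^LL$ is called \emph{adapted} if each $\tau(\sigma)$ normalizes $\widehat T$ and acts on it by an element of $W(R_0)w_\sigma$. In that case $\tau(\sigma)$ acts by $w_\sigma$ on the center of $\widehat L^0$. So $a_\theta a_\chi\tau$ is an L-parameter. An adapted parameter makes sense over every field with residue field $k$.

\begin{prop}\label{prop:gal}
Let $\tau$ be adapted. For $\mathrm{Re}(s)$ large, $C^H(s,a_\theta a_\chi\tau)^{-1}$ is a Laurent series in $q^{-s}$ whose coefficients are residual Mellin transforms. They belong to finitely many definable families, independent of $\tau$.
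\end{prop}

\begin{proof}
Through $\tau$, the Weil group permutes the coroots $\beta^\vee$ with $\beta$ in $N$. This action factors through a quotient of bounded order, hence through $\Gamma$. Let $F_\beta\subset E$ be the field of definition of $\beta^\vee$. The group $W_{F_\beta}$ acts through $\tau$ on the weight line of $\beta^\vee$ by a tame character $\zeta_\beta$. Therefore
$$r_j\circ(a_\theta a_\chi\tau)=\bigoplus_{\beta}\Ind_{W_{F_\beta}}^{W_F}\eta_\beta,\qquad \eta_\beta(z)=\zeta_\beta(z)\cdot(\theta,\chi)(\mathrm{N}_\beta(z))\quad(z\in F_\beta^\times).$$
Here $\beta$ runs over representatives of the orbits with $j(\beta)=j$. The map $\mathrm N_\beta:F_\beta^\times\to A\times D(F)$ is given by the norms of the cocharacters $\det_i\circ\beta^\vee$.

Inductivity and Tate's formula give, for $a$ large,
$$C^H(s,a_\theta a_\chi\tau)^{-1}=c_\psi^{-1}\prod_\beta\lambda(F_\beta/F,\psi)^{-1}\int_{\ord z\geq-a}\eta_\beta(z)\,|z|_{F_\beta}^{\,j(\beta)s-1}\,\psi^{-1}(\tr_{F_\beta/F}z)\,dz .$$
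One $a$ serves for all $\lambda\in\Lambda$, because the conductors of the $\eta_\beta$ have a common upper bound. The coefficient of $q^{-ls}$ is an integral over a compact set of tuples $(z_\beta)$. Let $y$ record their valuations and angular components, and let
$$h((z_\beta))=\Big(\prod_\beta\mathrm N_\beta(z_\beta),\ -\sum_\beta\tr z_\beta\Big).$$
The remaining factors are the $\zeta_\beta(z_\beta)$, the absolute values and the tame constants. They form a function $c(y)$, which by Section 3.3 is the same for all fields with residue field $k$. The formulas depend on $\tau$ only through its permutation action.
\end{proof}

Combining the two propositions, we see that
\begin{equation}\label{eq:defect}
\mathcal M^{H,\tau,l}(g,\lambda)=\text{the coefficient of $q^{-ls}$ in }\ Z(s)-\vol(N'_0)\,W_g(1)\,C^H(s,a_\theta a_\chi\tau)^{-1}
\end{equation}
is a residual Mellin transform. It is locally constant in $g$ and continuous in $\lambda$. When two fields are compared, we take $a$ large enough for both. The function \eqref{eq:defect} vanishes when $\pi(\theta)$ is not $\psi$-generic. If $W_g(1)\neq0$, then it vanishes for all $l$ exactly when $C^H(s,\pi(\theta)\otimes\chi)=C^H(s,a_\theta a_\chi\tau)$.

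\section{Asymptotics of characters and non-singularity}

The parameters of Kaletha are defined when $\pi(\theta)$ is \emph{non-singular} \cite{Kal21,CF26a}. This is a condition on the depth-zero character $\theta_{-1}$ of $S(F)$ underlying $\kappa$. It asks that, for each coroot of $L^0$ over the maximal unramified extension, the composite of $\theta_{-1}$ with the norm of that coroot be non-trivial on units. It depends only on $\fd$.

In this section we show that genericity forces non-singularity. The method is a descent of characters, as in \cite{KM06,Spi18}. The use of regular germs follows \cite{DR10}, and a reduction of this kind is anticipated in \cite[Remark 4.2.2]{Kal21}. The facts on invariant distributions that we use are in \cite{HC99}.

\begin{lem}\label{lem:descent}
Let $F$ be unramified over $\mathbb Q_p$. If $\pi(\theta)$ is generic, then so is the depth-zero representation $\pi^0=\mathrm{c}\text{-}\!\Ind_{K^0}^{L^0(F)}\kappa$.
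\end{lem}

\begin{proof}
Since $F$ is unramified and $p$ is large, the exponential is a bijection from topologically nilpotent to topologically unipotent elements. Identify $\fl=\Lie L(F)$ with its dual by an invariant form, so that $\fl_{x,t}$ is dual to $\fl_{x,(-t)+}$ with respect to a suitable additive character $\psi_0$. Write $\theta_i(\exp Z)=\psi_0\langle X_i,Z\rangle$ with $X_i$ central in $\fl^i$, and put $X=\sum_iX_i$. By genericity of the $\theta_i$, the roots of $L^0$ vanish on $X$, and all other roots take values of negative valuation on $X$. The sign $\propto$ denotes equality up to a non-zero constant.

\emph{Step 1: an orbit formula.} Put $\fk=\fl^0_{x,0}+\sum_i\fl^{i+1}_{x,t_i/2}$. Let $f(Z)=\tr\rho(\exp Z)$ for topologically nilpotent $Z\in\fk$, and $f=0$ elsewhere. Define $f^0$ on $\fl^0$ in the same way from $\kappa$. Write $\rho=\kappa\otimes\rho_+$, put $K_{0+}=K\cap L(F)_{x,0+}$, and let $K_1$ be a maximal pro-$p$ subgroup of $K$.

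The orbit method applies to $K_1$ \cite{Gon09}. The representation of $K_1$ attached to $X$, and $\rho_+$, restrict to the same Heisenberg representation of $K_{0+}$. So they differ by a character of $K_1/K_{0+}$. This quotient is a maximal unipotent subgroup of the reductive quotient of $L^0$ at $x$. The character is invariant under its normalizer, and is therefore trivial. Kirillov's formula now gives
$$f(Z)\propto\mathbf 1_{\fk}(Z)\int_{K_{0+}}f^0(\mathrm{pr}\Ad(k)Z)\,\psi_0\langle X,\Ad(k)Z\rangle\,dk,$$
where $\mathrm{pr}$ is the orthogonal projection to $\fl^0$.

Let $K_+=L^0(F)_{x,0+}\prod_iL^{i+1}(F)_{x,(t_i/2)+}$. By Hensel's lemma, $(k,Y)\mapsto\Ad(k)(X+Y)$ maps $K_+\times\fl^0_{x,0}$ onto $X+\fl^0_{x,0}+\fk^\perp$. It has constant Jacobian, and it preserves the class of $Y$ modulo $\fl^0_{x,0+}$; compare \cite[\S8]{Yu01}. Taking Fourier transforms, we get
\begin{equation}\label{eq:orbit}
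\int_{\fl}\hat f(Y)\,\varphi(Y)\,dY\propto\int_{K_{0+}}\int_{\fl^0}\hat f^0(Y)\,\varphi(\Ad(k)(X+Y))\,dY\,dk\qquad(\varphi\in C_c^\infty(\fl)).
\end{equation}

\emph{Step 2: descent.} Let $Z_L$ be the center of $L(F)$, and define
$$\mathcal I(\varphi)=\int_{L(F)/Z_L}\int_{\fl}\hat f(Y)\,\varphi(\Ad(g)Y)\,dY\,dg .$$
Define $\mathcal I^0$ on $\fl^0$ in the same way from $f^0$. Since $f$ and $f^0$ are cusp forms, the inner integrals have compact support modulo the center. By Harish-Chandra's integral formula, $\mathcal I(\varphi)$ is proportional to the character of $\pi(\theta)$ at $\hat\varphi\circ\log$ whenever $\hat\varphi$ is supported near $0$. The same holds for $\mathcal I^0$ and $\pi^0$. The distribution $\mathcal I^0$ is supported on the open and closed invariant set $\fl^0_0=\bigcup_y\fl^0_{y,0}$.

For $Y\in\fl^0_0$, the determinant of $\mathrm{ad}(X+Y)$ on $\fl/\fl^0$ has constant non-zero absolute value. Hence the $g$ for which $\Ad(g)(X+\fl^0_0)$ meets the support of $\varphi$ form a relatively compact set modulo $L^0(F)$. Choose $\alpha\in C_c^\infty(L(F))$ whose integral over each coset $gL^0(F)$ in this set is $1$, and put
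$$\varphi^0(Y)=\mathbf 1_{\fl_0^0}(Y)\int\alpha(g)\,\varphi(\Ad(g)(X+Y))\,dg .$$
Write $O$ for orbital integrals normalized by the square root of the Weyl discriminant. By \eqref{eq:orbit},
$$\mathcal I(\varphi)\propto\mathcal I^0(\varphi^0),\qquad O(Y,\varphi^0)\propto O(X+Y,\varphi)\quad\text{for regular semisimple }Y\in\fl^0_0 .$$

\emph{Step 3: regular germs.} Since $\pi(\theta)$ is generic, some regular nilpotent orbit $\mathbb O$ occurs in its local character expansion \cite{Rod75,MW87}. Choose a function whose integral is non-zero over $\mathbb O$ and zero over all other nilpotent orbits. Let $\varphi$ be its dilate by a large even power of $\varpi^{-1}$. Then $\mathcal I(\varphi)\neq0$. Moreover $O(X+Y,\varphi)\propto\Gamma_{\mathbb O}(X+Y)$ for $Y\in\fl^0_0$, where $\Gamma_{\mathbb O}$ is the normalized Shalika germ.

By Shelstad's formula \cite{Shel89} (see also \cite{DR10}), the value of $\Gamma_{\mathbb O}$ at a regular element of a given Cartan subalgebra depends only on the values of the symmetric roots $\beta$, modulo norms from $F_\beta$ to $F_{\pm\beta}$. The ratio $\beta(X+\varpi^2Y)/\beta(X+Y)$ is $\varpi^2$ if $\beta$ is a root of $L^0$, and a principal unit otherwise. In both cases it is a norm. Hence $O(Y,\varphi^0)=O(\varpi^2Y,\varphi^0)$ on $\fl^0_0$.

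Put $\varphi^0_j(Y)=\varphi^0(\varpi^{2j}Y)$. It follows that $\varphi^0$ and $q^{-j|R_0|}\varphi^0_j$ have the same regular orbital integrals on $\fl^0_0$. By the density of these integrals and the local character expansion of $\pi^0$, we have for large $j$
$$0\neq\mathcal I^0(\varphi^0)=q^{-j|R_0|}\,\mathcal I^0(\varphi^0_j)\propto\sum_{\mathbb O'}c_{\mathbb O'}(\pi^0)\,q^{j(\dim\mathbb O'-|R_0|)}\,\mu_{\mathbb O'}(\varphi^0).$$
The implied constant is independent of $j$. As $j\to\infty$, only the regular orbits survive. One of them must have $c_{\mathbb O'}(\pi^0)\neq0$, so $\pi^0$ is generic by \cite{MW87}.
\end{proof}

\begin{prop}\label{prop:nonsing}
Let $F$ be any local field of large residue characteristic. If $\pi(\theta)$ is $\psi$-generic, then it is non-singular.
\end{prop}

\begin{proof}
By \eqref{eq:generic}, the residual Mellin transform $W_g(1)$ is not identically zero over $F$. By Proposition \ref{prop:transfer}, it is not identically zero over the unramified extension of $\mathbb Q_p$ with residue field $k$. So some representation over that field with residual datum $\fd$ is generic. We may therefore assume that $F$ is that field.

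By Lemma \ref{lem:descent}, $\pi^0$ is generic. By \cite[Lemma H.1 and Proposition H.2]{Kal21}, the vertex $x$ is absolutely special, and $\kappa$ contains a generic cuspidal representation $\kappa^\circ$ of the reductive quotient. A Gelfand-Graev representation has exactly one constituent in each rational Lusztig series, and it pairs to $\pm1$ with each Deligne-Lusztig character \cite[Chapter 14]{DM91}. So $\kappa^\circ$ occurs in every Deligne-Lusztig character of its series. As $\kappa^\circ$ is cuspidal, all the tori in this series are elliptic. The connected centralizer of the semisimple element that indexes the series is therefore a torus. This says that $\theta_{-1}$ is non-trivial on the norm of each coroot of the reductive quotient. At an absolutely special vertex, every coroot over the maximal unramified extension has a multiple among these. Hence $\theta_{-1}$ is non-singular.
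\end{proof}

\section{Proof of the equality}

Let $\fd$ be non-singular. Kaletha's parameter of $\pi(\theta)$ is the parameter of the character $\theta_{-1}\prod_i\theta_i|_S$, composed with an L-embedding ${}^LS\to{}^LL$ \cite{Kal21,CF26a}. The embedding is given by the Langlands-Shelstad formula, applied to the $\chi$-data of \cite[\S4.2]{FKS23}. These $\chi$-data are tame characters determined by $\bar\theta$. The sign character of \cite{FKS23}, which enters the normalization of $\theta_{-1}$, is also a function of $\fd$. Consequently
$$\phi^{\Kal}_{\pi(\theta)}=a_\theta\,\xi,$$
where $\xi$ is an adapted parameter that depends only on $\fd$, and not on the field. We use the following part of the main theorem of \cite{CF26b}. It holds in any characteristic, for tame $L$ and for $p$ prime to the order of the Weyl group.

\begin{thm}[Cotner-Feng]\label{thm:CF}
Let $\pi(\theta)$ be non-singular. Then $\phi^{\FS}_{\pi(\theta)}$ is irreducible, and it is conjugate to $\phi^{\Kal}_{\pi(\theta)}$ on the Weil group of a finite unramified extension. If $S$ is maximally unramified in $L$, the two are conjugate on $W_F$.
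\end{thm}

Let $C$ be the centralizer of $\xi(I_F)$ in $\widehat L^0$. Let $C_1\subset C$ be the common kernel of the $\Gamma$-invariant characters of $\widehat L$. Fix a Frobenius element $\Fr$. Conjugation by $C$ commutes with multiplication by $a_\theta$.

\begin{lem}\label{lem:finite}
Over any field with residue field $k$, the parameter $\phi^{\FS}_{\pi(\theta)}$ is conjugate to $a_\theta\tau$, where $\tau$ is adapted, $\tau=\xi$ on inertia, and $\tau(\Fr)\in C_1\xi(\Fr)$. The $C$-conjugacy class of $\tau$ lies in a set of bounded size that depends only on $\fd$.
\end{lem}

\begin{proof}
Conjugate $\phi=\phi^{\FS}_{\pi(\theta)}$ so that it agrees with $a_\theta\xi$ on inertia. Then $\phi(\Fr)=c\cdot(a_\theta\xi)(\Fr)$, where $c$ centralizes the image of inertia. By genericity of the $\theta_i$, the roots of $\widehat L$ that are trivial on $a_\theta(P_F)$ are those of $\widehat L^0$. The centralizer of this $p$-group is connected, since $p$ is large, so it is $\widehat L^0$. Hence $c\in C$, and $\phi=a_\theta\tau$ with $\tau=\xi$ on inertia and $\tau(\Fr)=c\,\xi(\Fr)$. Both $\phi^{\FS}$ and $\phi^{\Kal}$ are compatible with central characters, so $c\in C_1$.

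The fixed points of $\tau(\Fr)$ in $C$ centralize $\phi$. Since $\phi$ is irreducible, its centralizer is finite modulo $Z(\widehat L)^\Gamma$. The latter group meets $C_1$ in a finite group. So $\tau(\Fr)$ has finitely many fixed points in $C_1^\circ$. By \cite[10.1 and 10.12]{Ste68}, the reductive group $C_1^\circ$ is a torus, and all elements of $C_1^\circ\tau(\Fr)$ are conjugate under $C_1^\circ$. Thus the class of $\tau$ is determined by the component of $c$ in $C_1$.

It follows also that $C^\circ$ is a torus. The group $\xi(I_F)$ is cyclic. It preserves a Borel subgroup of $\widehat L^0$ containing $\widehat T$, because $S$ is maximally unramified in $L^0$. Hence $C^\circ=(\widehat T^{I_F})^\circ$, and the centralizer of this torus in $\widehat L^0$ is $\widehat T$. So $C$ normalizes $\widehat T$, and $\tau$ is adapted. Finally, $C_1$ is an extension of a subgroup of $W(R_0)$ by $C_1\cap\widehat T$. This last group depends only on the action of $\Gamma$ on the root datum, so it belongs to a finite list. The number of components of $C_1$ is therefore bounded.
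\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sc}]
After a twist we may assume that $\pi=\pi(\theta)$. Let $\fd$ be its residual datum, which is non-singular by Proposition \ref{prop:nonsing}. Choose $g\in\mathcal T$ with $W_g(1)\ne0$, and choose $\mathcal G$ to contain $g$. Put $F'=k((t))$. Proposition \ref{prop:transfer}, applied to $W_g(1)$, shows that $\mathcal T$ is non-empty over $F'$.

Let $\Delta$ be a set of representatives for the classes of those $\tau$ in Lemma \ref{lem:finite} that occur over $F'$. That is, $a_{\theta'}\tau$ is the Fargues-Scholze parameter of $\pi(\theta')$ for some $\theta'$ over $F'$ with leading term $\bar\theta$. The size of $\Delta$ is bounded. We claim that \eqref{eq:sc} holds with $\phi_\pi=a_\theta\tau$ for at least one $\tau\in\Delta$.

Both sides of \eqref{eq:sc} are rational in unramified twists, so it is enough to consider unitary $\chi$. Suppose the claim is false. Then for each $\tau\in\Delta$ there are $H_\tau\in\mathcal H$, a unitary character $\chi_\tau$ and an exponent $l_\tau$ such that
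$$\mathcal M^{H_\tau,\tau,l_\tau}(g,(\theta,\chi_\tau,\psi))\neq0 .$$
Choose the level in $\mathcal A_+$ so that all the $\chi_\tau$ are trivial on the corresponding subgroup of $D(F)$. Consider the product
$$\mathcal M\big(g,(\theta,(\chi_\tau)_\tau,\psi)\big)=\prod_{\tau\in\Delta}\mathcal M^{H_\tau,\tau,l_\tau}(g,(\theta,\chi_\tau,\psi)),$$
now with all its arguments allowed to vary. It is a residual Mellin transform for the group $A\times D(F)^\Delta\times F$, and it is not identically zero over $F$. The number of factors is bounded, so $\mathcal M$ belongs to one of finitely many definable families that depend only on $n$. We take $p_0(n)$ larger than the constants of Proposition \ref{prop:transfer} for these families. Then $\mathcal M$ is not identically zero over $F'$.

On the other hand, let $(g',(\theta',(\chi'_\tau)_\tau,\psi'))$ be any point over $F'$. If $\pi(\theta')$ is not $\psi'$-generic, every factor vanishes. Otherwise, choose $\tau\in\Delta$ such that $a_{\theta'}\tau$ is the Fargues-Scholze parameter of $\pi(\theta')$. Then $a_{\theta'}a_{\chi'_\tau}\tau$ is that of $\pi(\theta')\otimes\chi'_\tau$. By Theorem \ref{thm:charp}, the factor indexed by $\tau$ vanishes. So $\mathcal M$ is identically zero over $F'$. This contradiction proves the claim.

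It remains to compare $\phi_\pi=a_\theta\tau$ with $\phi_\pi^{\FS}$. By Theorem \ref{thm:CF} over $F'$, the parameters $a_{\theta'}\tau$ and $a_{\theta'}\xi$ are conjugate over a finite unramified extension. They agree on inertia, so the conjugating element lies in $C$. Hence $\tau$ and $\xi$ are $C$-conjugate over that extension, and the same is then true of $\phi_\pi$ and $\phi_\pi^{\Kal}$. In particular $\phi_\pi$ is semisimple. If $S$ is maximally unramified, no extension is needed. Theorem \ref{thm:CF} over $F$ turns these statements into the required ones about $\phi_\pi^{\FS}$. The assertion on characters of ${}^LL$ follows from Lemma \ref{lem:finite}, applied over $F$ and $F'$, since these characters are trivial on $C_1$.
\end{proof}

The last paragraph also shows that if $\phi^{\FS}=\phi^{\Kal}$ for the representations $\pi(\theta')$ over $k((t))$, then $\Delta$ consists of the class of $\xi$ alone. In that case \eqref{eq:sc} holds for Kaletha's parameter over every $p$-adic field with residue field $k$.

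\begin{proof}[Proof of Corollary \ref{cor:main}]
After an unramified twist, $\pi$ is unitary. Then $\phi_\pi^{\Kal}$ has bounded image, and hence so has $\phi_\pi$. Put $V=r_i\circ\phi_\pi$. The poles of $L(s,V)$ and of $L(1-s,V^\vee)$ lie on the lines $\mathrm{Re}(s)=0$ and $\mathrm{Re}(s)=1$, so they do not cancel in $\gamma(s,V,\psi)$. Thus $L(s,V)^{-1}$ is the normalized numerator of $\gamma^{\Sh}(s,\pi,r_i,\psi)$. This is the definition of the Langlands-Shahidi $L$-factor \cite[\S7]{Sha90}, and the equality of the $\epsilon$-factors follows.

Put $V'=r_i\circ\phi_\pi^{\FS}$. Then $V$ and $V'$ are isomorphic over an unramified extension, say of degree $m$, so they have the same conductor. Inductivity of $\epsilon$-factors for this extension gives $\epsilon(s,V,\psi)^m=\epsilon(s,V',\psi)^m$. When there are no inertia invariants, the $\gamma$-factors equal the $\epsilon$-factors, and the last assertion follows.
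\end{proof}

\end{document}
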